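\documentclass[12pt,twoside,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\IS}{\mathbb{S}}
\newcommand{\IH}{\mathbb{H}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\td}[1]{\widetilde{#1}}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Int}{int}

\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
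\newtheorem{Claim}[equation]{Claim}

\title[Morse resolution of flows with arbitrary singularities]{Morse resolution of mean curvature flows with arbitrary singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every compact two-sided Brakke flow of hypersurfaces of dimension $n\geq3$ has a smooth Morse resolution whose critical points have index at least two.
Nothing is assumed about the singularities, and both the bound and the restriction on $n$ are sharp.
For outermost flows, higher indices follow from the Gaussian density alone.
If all densities are below the entropy of $\IS^{m-1}$, then the spacetime track is approximated by hypersurfaces on which time is a Morse function with indices at least $m+1$, and for $m<n/2$ these can be made to coincide with the flow away from its singular set.
Consequently, in every dimension, a closed connected hypersurface with entropy at most that of $\IR\times\IS^{n-1}$ is isotopic to a round sphere.
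\end{abstract}

\maketitle

\section{Introduction}

A basic problem about weak mean curvature flow is to determine which changes of topology can occur at singular times.
White~\cite{WhiteTopology} found homological restrictions that hold for every level set flow.
Descriptions in terms of handles have so far relied on the singularities being cylindrical.
Sun--Wang--Xue~\cite{SWX} identified the surgery performed at a nondegenerate cylindrical singularity, and Sz\'ekelyhidi~\cite{Sz} and Daniels-Holgate--Hershkovits--Sz\'ekelyhidi~\cite{DHS} showed how to perturb cylindrical singularities into nondegenerate ones.
Bamler--Schulze--Wang~\cite{BSW} proved that if all singular tangent flows are multiplicity-one cylinders $\IR^k\times\IS^{n-k}$ with $k\leq k_0$, then the spacetime track can be smoothed near its singular set so that time becomes a Morse function with indices at least $n-k_0+1$.
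Other flows can be reached by perturbation when cylindrical singularities are generic.
This is known for surfaces~\cite{CCMS,CCS,BK} and, under entropy bounds, for $n\leq5$~\cite{CMS}.

In this paper we remove the cylindrical hypothesis from the theorem of~\cite{BSW}.
For $k_0=n-1$ and $n\geq3$, no assumption on the singularities is needed in its place.
For smaller $k_0$ we replace it by a sharp bound on the Gaussian density.
This gives the full conclusion of~\cite{BSW} when $k_0>n/2$, and an approximate version, with the same index bound, for every $k_0$.
The approximate version already extends to all dimensions the low-entropy Schoenflies theorem of Bernstein--Wang~\cite{BW1,BW2}, which was known for $n\leq5$ by~\cite{CCMSlow,CMS}.

Here is an outline of the argument.
We do not smooth the flow itself.
Instead we enclose it between two smooth barriers which, as time runs \emph{backwards}, may shrink in any way but grow only by handles of index at most $k_0$.
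A hypersurface between the barriers can then be carried backwards using only handles of index at most $k_0$, and for $k_0>n/2$ general position straightens it along the regular part of the flow.
For $k_0=n-1$ the barriers are level sets of a smoothed distance function.
Under the density bound they are assembled from nearby flows: after each time step $h$ we move to a flow whose initial surface is further out by a small multiple of $h$.
Near a noncylindrical singularity the two flows are so far apart that the barrier only shrinks in backward time.
Everywhere else the flow looks convex, and a convolution has the right index.

Several ingredients come from earlier work.
Our inequality for the logarithm of the distance is a parabolic analogue of the convexity used by Sha~\cite{Sha} and Wu~\cite{Wu} for $p$-convex domains, and is related to Ilmanen's localized avoidance principle (see~\cite[Appendix~C]{CCMS}).
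The fast separation of nearby flows at noncylindrical singularities is the mechanism behind~\cite{CCMS,CCMSlow,CMS}.
There it is played against the dimension of the singular set, which restricts $n$; we use it in a way that requires no dimension count.
The idea of controlling the index of a convolution by a blow-up argument is from~\cite{BSW}, and as there, the blow-up limits are identified by the theory of Bamler--Lai~\cite{BL}.
Only the density theorem depends on~\cite{BL}.

\section{Statement of the results}

Throughout, $n\geq2$ and $\MM=(\mu_t)$ is an $n$-dimensional integral Brakke flow with compact support $Z\subset\IR^{n+1}\times[0,T]$.
A point of $Z$ is regular if near it $\MM$ is a smooth multiplicity-one flow.
We assume that all points at times $0$ and $T$ are regular, that $Z_0\neq\emptyset$, and we allow $Z_T=\emptyset$.
Subscripts denote time slices, $\bt$ is the time function, and $\nabla$ and $D^2$ are spatial derivatives.

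We call $\MM$ \emph{two-sided} if the complement of $Z$ is a disjoint union of two open sets $\OO^+$ and $\OO^-$ that lie on opposite sides of $Z$ at each regular point.
No condition is imposed at singular points.

\begin{Theorem}[Arbitrary singularities]\label{Thm_main}
Let $n\geq3$ and let $\MM$ be two-sided.
For each open neighborhood $\UU\subset\IR^{n+1}\times(0,T)$ of $\MM^{\sing}$ there is a compact smooth embedded hypersurface $\XX\subset\IR^{n+1}\times[0,T]$ such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\XX$ and $Z$ coincide outside $\UU$, and $\partial\XX=(Z_0\times\{0\})\cup(Z_T\times\{T\})$;
\item $\bt|_\XX$ is a Morse function with distinct critical values and no critical point outside $\UU$;
\item each of its critical points has index at least $2$.
\end{enumerate}
\end{Theorem}

We call a hypersurface with properties (a) and (b) a \emph{Morse resolution}.
The theorem says that the flow can be replaced, arbitrarily close to its singular set, by isotopies and finitely many surgeries, none of which creates a new component or joins two sheets by a tube.
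The singularities may have higher multiplicity or singular tangent flows, and the flow need not be unique.

Two-sidedness is necessary.
Indeed, a Morse resolution separates spacetime, and as $\UU$ shrinks a diagonal argument assigns a side to each component of the complement of $Z$.
The restriction $n\geq3$ is necessary as well; see Section~\ref{sec_2d}.

\medskip

To state the second result, let $K_0$ be the compact domain bounded by $Z_0$.
Let $v$ be the level set solution whose initial value is the signed distance to $Z_0$, negative in $K_0$ and truncated at $\pm1$, and put $\KK^s:=\{v\leq s\}$.
The flow $\MM$ is \emph{outermost} if $Z=\partial\KK^0\cap\{\bt\leq T\}$.
Every closed embedded hypersurface is the initial slice of a unit-regular outermost flow~\cite[Appendix~B]{HWfat}.
We write $\Theta$ for the Gaussian density and $\la$ for the entropy, and recall from~\cite{Stone} that
\[
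 2=\la(\IS^0)>\la(\IS^1)>\la(\IS^2)>\ldots,\qquad \la(\IR^k\times\IS^{n-k})=\la(\IS^{n-k}).
\]

\begin{Theorem}[Density bound]\label{Thm_density}
Let $\MM$ be unit-regular and outermost, let $0\leq k_0\leq n-1$, and suppose that
\[
 \Theta(q)<\la(\IS^{n-k_0-1})\qquad\text{for all }q\in\MM^{\sing}.
\]
\begin{enumerate}[label=\textup{(\roman*)}]
\item Every neighborhood $\WW$ of $Z$ contains a compact smooth hypersurface $\XX$, with boundary in $\{\bt=0\}\cup\{\bt=T\}$, on which $\bt$ is a Morse function with interior critical points, all of index at least $n-k_0+1$.
It coincides with $Z$ near time $T$ and bounds a region that coincides with $\KK^0$ outside $\WW$.
\item If $2k_0\geq n+1$, then for every $\UU$ there is a Morse resolution all of whose indices are at least $n-k_0+1$.
\end{enumerate}
\end{Theorem}

The flows treated in~\cite{BSW} are outermost by~\cite{HWfat,BL} and satisfy this density bound with the same $k_0$.
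So part (ii) contains the theorem of~\cite{BSW} in the range $2k_0\geq n+1$.
We do not know whether (ii) remains true for $2k_0\leq n$.
In that range, for $n\geq3$, we obtain the sharp index for the approximations in (i), but only the bound $\lfloor(n+1)/2\rfloor$ for Morse resolutions, by applying (ii) with a larger $k_0$.

The numerical bounds cannot be improved.
Let $Z_0$ bound a thin tube around a round $\IS^k$, $1\leq k\leq n-1$, and let $T$ exceed the extinction time.
The flow stays in the tube.
A linking $(n-k)$-sphere is homologically nontrivial in the outer region at time $0$ and bounds at time $T$.
The outer region of $\XX$ arises from its initial slice by attaching cells whose dimensions are indices of critical points.
So the index $n-k+1$ occurs once $\UU$ or $\WW$ is small.
Taking $k=n-1$ shows that Theorem~\ref{Thm_main} is sharp.
The entropy of these tubes tends to $\la(\IS^{n-k})$ as they become thinner, so taking $k=k_0+1\leq n-1$ shows that the threshold in Theorem~\ref{Thm_density} cannot be raised.

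\begin{Corollary}\label{Cor_entropy}
Let $M\subset\IR^{n+1}$ be a closed connected embedded hypersurface with $\la(M)\leq\la(\IS^{n-k-1})$, where $0\leq k\leq n-1$.
Then $H_j(M;\mathbb{Z})=0$ for $k<j<n-k$.
If $k=0$, then $M$ is smoothly isotopic to a round sphere.
\end{Corollary}

For closed self-shrinkers, sharp homological bounds of this kind are due to Hershkovits--White~\cite{HWentropy}.
The isotopy statement is new for $n\geq6$; for $n\leq5$ we quote it from~\cite{CMS}.

\section{Proof}\label{sec_proof}

We first reduce both theorems to the construction of barriers.
Let $\MM$ be two-sided.
After shrinking $\UU$, choose $0<a<b<T$ with $\overline{\UU}\subset\{a<\bt<b\}$.
Inside the regular part of $Z\cap\{a\leq\bt\leq b\}$, choose compact smooth domains $\RR\Subset\RR'$ such that the interior of $\RR$ contains all points that are not in $\UU$, and such that $\bt$ is Morse with distinct critical values on the relative boundary $\partial\RR$.
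The spatial normal segments over $\RR'$ form, for small $z_0$, a tube $\RR'\times[-z_0,z_0]$ that meets $Z$ only in $\RR'$.
We orient the normal coordinate $z$ so that it is negative in $\OO^+$.

A \emph{pair of $k$-barriers} in a neighborhood $\WW$ of $Z$ consists of disjoint closed smooth domains $\Omega^\pm\subset\IR^{n+1}\times[a,b]$ with the following properties:
\begin{enumerate}[label=(B\arabic*)]
\item $\Omega^\pm$ coincides with $\OO^\pm$ outside $\WW$.
\item In the tube, $\Omega^+=\{z\leq h^+\}$ and $\Omega^-=\{z\geq h^-\}$ for smooth functions $h^+<h^-$ on $\RR'$ with values in $(-z_0,z_0)$.
\item If $\Omega^+$ or $\Omega^-$ has the form $\{t\leq u(x)\}$ near a boundary point at which $\nabla u=0$, then $D^2u$ has at least $n-k+1$ negative eigenvalues there.
\end{enumerate}
Nothing is required where a barrier has the form $\{t\geq u(x)\}$.

A \emph{$k$-move} changes a closed smooth domain $K$ either by a compactly supported ambient isotopy, or by attaching an embedded handle of index at most $k$ to $K$ or to its complement.

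\begin{Lemma}\label{Lem_straight}
Let $1\leq l\leq2k$, and let $K\subset\IR^l$ be a closed smooth domain that coincides with $\IH:=\{x_l\leq0\}$ outside a compact set.
Then finitely many $k$-moves turn $K$ into $\IH$.
\end{Lemma}

\begin{proof}
Write $K=\{f\leq0\}$ for a Morse function $f$ that equals $x_l$ outside a compact set.
Up to isotopy, this presents $K$ as $\IH$ with finitely many handles attached, which we order by increasing index.
Removing the last handle, of index $i$, amounts to attaching a handle of index $l-i$ to the complement.
So we can remove all handles of index at least $l-k$.
The remaining handles $h_1,\ldots,h_N$ have index at most $m:=l-k-1$, and we have $2m+2\leq l$ and $m+1\leq k$.

The core of $h_1$ is a disk of dimension $i\leq m$, properly embedded in the complementary half-space.
Since $2i+2\leq l$, it is unknotted by general position.
So there is a handle $h'$ of index $i+1\leq k$, attached to $\IH\cup h_1$, such that $\IH\cup h_1\cup h'$ is isotopic to $\IH$.
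The handles $h_2,\ldots,h_N$ thicken a finite union of descending disks of dimension at most $m$.
As $(m+1)+m<l$, general position makes the core of $h'$, including its boundary, disjoint from these disks.
After thinning the handles by an isotopy, we can therefore attach $h'$ to $K$.
The result is isotopic to $\IH$ with $N-1$ handles of index at most $m$, and we conclude by induction.
\end{proof}

\begin{Proposition}\label{Prop_barriers}
Suppose that there is a pair of $k$-barriers in every neighborhood of $Z$.
Then the conclusion of Theorem~\ref{Thm_density}\textup{(i)} holds with $k_0=k$ and with $\OO^+$ in place of $\KK^0$.
If $2k\geq n+1$, then $\MM$ has a Morse resolution with indices at least $n-k+1$.
\end{Proposition}

\begin{proof}
Take barriers in a very thin neighborhood of $Z$, so that $h^\pm$ are very small.
Apply to $\Omega^\pm$ a time-preserving diffeomorphism that moves points slightly along the fibers of the tube, to arrange $h^+<0<h^-$ near $\RR$.
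This preserves (B3), and the region between the barriers still lies in $\WW$ and in the union of $\UU$ with the tube over $\RR$.
Reparametrize the fibers so that $h^\pm=\mp1$ near $\RR$.
Condition (B3) is open, so a small perturbation outside the tube makes $\bt$ Morse on $\partial\Omega^\pm$, with critical values distinct from each other and from those on $\partial\RR$.

Call a closed smooth domain $K\subset\IR^{n+1}$ \emph{adapted} at time $t$ if $\Omega_t^+\subset\Int K$, $K\cap\Omega_t^-=\emptyset$, and $K$ coincides with $\{z\leq0\}$ near $\RR_t\times[-1,1]$.
For $t$ near $b$ we have $\RR_t=Z_t$, and the closure of $\OO^+_t$ is adapted.
Assuming $2k\geq n+1$, we now let $t$ decrease and keep $K$ adapted by $k$-moves.

Outside short intervals around the critical values, the triple $(\Omega_t^+,\Omega_t^-,\RR_t)$ moves by an ambient isotopy that respects the product structure near $\RR_t\times[-1,1]$.
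We let this isotopy carry $K$.
In each of the short intervals, up to such an isotopy, one of the three sets changes monotonically by one handle and the other two are fixed.
If that set shrinks, $K$ remains adapted.
If it grows, we modify $K$ just before the interval so that it is also adapted to the enlarged triple.

Suppose that $\Omega_t^+$ gains a handle with core disk $D$.
The handle is disjoint from $\Omega_t^-$ and from the tube, and $\dim D\leq k$ by (B3).
After a small isotopy of $K$, the disk is transverse to $\partial K$.
Then $D\setminus\Int K$ is a compact manifold of dimension at most $k$ with boundary in $\partial K$.
Decompose it into handles relative to its boundary, thicken them, and attach them to $K$.
These are $k$-moves, and afterwards $D\subset\Int K$.
An isotopy supported near the handle now makes $K$ contain the whole handle.
The case of $\Omega^-_t$ is symmetric.

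Suppose next that $\RR_t$ gains a handle with core disk $D$, of dimension $j\leq n$.
Consider the slab $Q:=D\times[-1,1]$.
Since $K$ is adapted, $K\cap Q$ coincides with $\{z\leq0\}$ near $\partial Q$, and we may assume that $\partial K$ is transverse to $Q$.
As $j+1\leq2k$, Lemma~\ref{Lem_straight} turns $K\cap Q$ into $Q\cap\{z\leq0\}$ by $k$-moves in the interior of $Q$.
Each of these is induced by a $k$-move in $\IR^{n+1}$ supported near it: isotopies extend, and a handle in $Q$ times a small normal disk is a handle of the same index.
By transversality, a further isotopy makes $K$ coincide with $\{z\leq0\}$ near $Q$.
An isotopy that preserves $z$ on $\{|z|\leq1\}$ then spreads this over the whole handle.

All these moves are supported between the barriers and away from $\RR_t\times[-1,1]$.
We perform them one after another in short time intervals and let $\XX$ be the trace of $\partial K$.
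A handle of index $i\leq k$ contributes one nondegenerate critical point of $-\bt$ of index $i$, so $\bt$ has index $n+1-i\geq n-k+1$ there.
The hypersurface $\XX$ lies between the barriers and coincides with $Z$ in a neighborhood of $\RR\times[-1,1]$.
In particular it coincides with $Z$ near the times $a$ and $b$, and extending it by $Z$ gives the Morse resolution.

For the first assertion, we start in the same way but drop the condition involving $\RR_t$ from the definition of adapted.
Then Lemma~\ref{Lem_straight} is not needed, so $k$ is arbitrary.
We continue from time $a$ to time $0$ by an ambient isotopy that follows the smooth flow.
\end{proof}

We turn to the barriers.
The support $Z$ of an integral Brakke flow has the following two standard properties~\cite{Ilmanen,AS,HWavoid}.
First, by comparison with shrinking spheres,
\begin{equation}\label{eq_spheres}
 t\longmapsto\dist(x,Z_t)^2+2nt\quad\text{is nondecreasing}.
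\end{equation}
Second, if $\psi$ is smooth, $q\in Z$, $\bt(q)>0$, $\nabla\psi(q)\neq0$, and the restriction of $\psi$ to $Z\cap\{\bt\leq\bt(q)\}$ has a local maximum at $q$, then
\begin{equation}\label{eq_MP}
 \partial_t\psi\geq\tr_{(\nabla\psi)^\perp}D^2\psi\qquad\text{at }q.
\end{equation}
Define the parabolic distance $\rho=\rho_Z\geq0$ by
\[
 \rho(x,t)^2:=\min\big\{|x-y|^2+2n(t-t'):(y,t')\in Z,\ t'\leq t\big\}.
\]
It vanishes exactly on $Z$ and is $1$-Lipschitz in $x$.
By~\eqref{eq_spheres}, $\rho^2$ is $2n$-Lipschitz in $t$.

\begin{Lemma}\label{Lem_log}
For every $n$-plane $P\subset\IR^{n+1}$, the function $g:=\log\rho$ satisfies
\begin{equation}\label{eq_super}
 \partial_tg\geq\tr_PD^2g
\end{equation}
in the viscosity sense on $\{0<\bt<T\}\setminus Z$.
Hence its spacetime mollifications satisfy~\eqref{eq_super} classically, for all $P$.
\end{Lemma}

\begin{proof}
Let $\phi$ be smooth and touch $g$ from below at $(x_0,t_0)$, and let $(y_0,t')$ attain the minimum defining $\rho(x_0,t_0)$.
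If $t'<t_0$, then $\phi$ also touches $\frac12\log(|x-y_0|^2+2n(t-t'))$ from below.
The argument of the logarithm satisfies~\eqref{eq_super} with equality, so the inequality for $\phi$ follows from concavity.

If $t'=t_0$, write $x_0-y_0=r\nu$ with $|\nu|=1$.
Then $\phi(x,t)\leq\log|x-y|$ for $(y,t)\in Z$, with equality at $(x_0,y_0,t_0)$.
In particular $\nabla\phi(x_0,t_0)=\nu/r$.
Let $S$ be the rotation in a $2$-plane containing $\nu$, by an angle $\vartheta\in[0,\pi/2]$, that takes $\nu^\perp$ to $P$.
The function
\[
 \psi(y,t):=\phi\big(x_0+S(y-y_0),t\big)-\log\big|r\nu+(S-I)(y-y_0)\big|
\]
has a local maximum on $Z$ at $(y_0,t_0)$, and its gradient there is $\nu/r$.
The map $S-I$ annihilates all but one vector $e$ of a suitable orthonormal basis of $\nu^\perp$, and $\xi:=(S-I)e$ satisfies $|\xi|^2=2-2\cos\vartheta$ and $(\xi\cdot\nu)^2=\sin^2\vartheta$.
So~\eqref{eq_MP} gives
\[
 \partial_t\phi-\tr_PD^2\phi\geq\frac{2(\xi\cdot\nu)^2-|\xi|^2}{r^2}
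 =\frac{2\cos\vartheta\,(1-\cos\vartheta)}{r^2}\geq0.
\]
Finally, \eqref{eq_super} is linear with constant coefficients.
So it also holds in the sense of distributions~\cite{Ishii} and is preserved by convolution.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_main}]
Given $\WW$, choose $0<r<z_0/2$ with $\{\rho\leq2r\}\subset\WW$.
Let $\td g$ be a mollification of $g$ that is uniformly very close to $g$ on $\{\rho\geq r/2,\ a\leq\bt\leq b\}$, and let $c$ be a regular value of $\td g$ very close to $\log r$.
On $[a,b]$ set
\[
 \Omega^\pm:=\OO^\pm\cap\{\rho>r/2,\ \td g\geq c\}.
\]
Then (B1) holds.
If $z_0$ is small, then $\rho=|z|$ on a slightly larger tube, which gives (B2).
At a point as in (B3) we have $\partial_t\td g<0$ and $D^2u=D^2\td g/|\partial_t\td g|$.
By Lemma~\ref{Lem_log}, the trace of $D^2u$ on every $n$-plane is negative, so $D^2u$ has at least two negative eigenvalues.
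Thus $\Omega^\pm$ are $(n-1)$-barriers.
Since $2(n-1)\geq n+1$ for $n\geq3$, Proposition~\ref{Prop_barriers} finishes the proof.
\end{proof}

\section{The low density case}

In this section $\MM$ is as in Theorem~\ref{Thm_density} and $k:=k_0$.
Our aim is to construct $k$-barriers.
A \emph{model} is an ancient unit-regular integral Brakke flow whose tangent flow at infinity is a multiplicity-one cylinder $\IR^{k'}\times\IS^{n-k'}$ with $k'\leq k$.
We use three results of Bamler--Lai~\cite[Theorems~1.2, 1.10 and 1.15]{BL}.
\begin{enumerate}[label=(M\arabic*)]
\item A model bounds a decreasing family of closed convex sets $C_t$, and is smooth with positive mean curvature until it becomes extinct.
\item Every sequence of models subconverges to a model, a static multiplicity-one plane, or the empty flow.
\item Suppose that unit-regular integral Brakke flows converge smoothly at time $-1$ to such a cylinder.
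Then there are $\eps_j\to0$ such that at each regular point of the $j$-th flow in $B_1\times[-1,1]$ we have $H\neq0$, and after centering there and rescaling to $|H|=1$, the flow is smoothly $\eps_j$-close to a model on $B_{1/\eps_j}\times[-1/\eps_j,0]$.
\end{enumerate}
The sets $C_t$ contain no affine subspace of dimension $k+1$, because such a subspace would lie in all earlier slices and hence, after translation, in the asymptotic solid cylinder.

For small $s>0$, let $\MM^s$ be a unit-regular integral Brakke flow that starts from the boundary of the $s$-neighborhood of $K_0$ and has support $Z^s:=\partial\KK^s$.
The flows of~\cite[Appendix~B]{HWfat} are limits of flows obtained by elliptic regularization, so we may take $\MM^s$ to be cyclic mod $2$~\cite{WhiteCyclic}.
They have uniformly bounded area ratios.
Since $v$ is $1$-Lipschitz in $x$, the slices $Z^s_t$ and $Z^{s'}_t$ are at distance at least $|s-s'|$.
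Together with~\eqref{eq_spheres} this gives
\begin{equation}\label{eq_avoid}
 \rho_{Z^{s'}}\geq|s-s'|/\sqrt2\qquad\text{on }Z^s.
\end{equation}
We write $\Theta(\MM^s,q,r)$ for the Gaussian density ratio at scale $r$ and $\Phi_q$ for the $n$-dimensional backward heat kernel centered at $q$.

\begin{Lemma}\label{Lem_nearby}
There are $\Lambda<\la(\IS^{n-k-1})$ and $r_0,s_0>0$ such that $\Theta(\MM^s,q,r)\leq\Lambda$ whenever $s\leq s_0$, $r\leq r_0$ and $a/2\leq\bt(q)\leq T$.
Near each regular point of $\MM$, the flows $\MM^s$ converge smoothly and with multiplicity one to $\MM$ as $s\to0$, and $\KK^0$ lies on exactly one side of $Z$.
\end{Lemma}

\begin{proof}
Let $\MM'=(\mu'_t)$ be a subsequential limit of the $\MM^s$.
Its support lies in $Z$.
Since $\MM$ is unit-regular and has densities below $2$, no singular point has a static plane as a tangent flow.
By stratification~\cite{WhiteStrat}, $\mu_t$ is therefore the restriction of $\HH^n$ to $Z_t$ for almost every $t$.

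Let $t^*\in(0,T]$ be maximal such that $\MM'$ has densities below $2$ at all times before $t^*$.
For almost every $t<t^*$ the multiplicity of $\mu'_t$ is an integer below $2$, so $\mu'_t\leq\mu_t$.
Hence the densities of $\MM'$ are at most those of $\MM$ up to and including time $t^*$.
Upper semicontinuity of the density now forces $t^*=T$.
As $\MM'$ was arbitrary, the first assertion follows by monotonicity and compactness, for any $\Lambda$ between $\max\Theta$ and $\la(\IS^{n-k-1})$.

At a regular point of $\MM$ the same comparison gives density ratios close to $1$.
Since $Z^s$ comes close to each point of $\partial\KK^0$, the local regularity theorem~\cite{WhiteReg} shows that $Z^s$ is a single graph that converges smoothly.
At least one side of $Z$ is outside $\KK^0$.
If both were, then $Z^s$ would meet each short normal segment twice.
\end{proof}

So $\MM$ is two-sided, with $\OO^+=\Int\KK^0$.
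Moreover, all blow-up limits of the flows $\MM^s$ at points with times in $[a,b]$ are unit-regular and cyclic, with entropy at most $\Lambda<2$.

We will use the following mean value inequality.
Let $s\neq s'$, $\rho=\rho_{Z^{s'}}$, $x_0\in\IR^{n+1}$, and let $c_1,c_2$ be constants.
Then
\begin{equation}\label{eq_mean}
 f(q)\leq\int f\,\Phi_q\,d\mu^s_t\qquad\text{for}\quad
 f:=\big(c_1-c_2(|x-x_0|^2+2n\bt)-\log\rho\big)_+,
\end{equation}
whenever $q\in Z^s$ and $0<t<\bt(q)<T$.
Indeed, after mollifying $\log\rho$ and replacing the positive part by a smooth convex nondecreasing function, Lemma~\ref{Lem_log} gives $\partial_tf\leq\tr_PD^2f$ for all $P$.
So~\eqref{eq_mean} follows from the weighted monotonicity formula~\cite{Ecker} and the fact that the density is at least $1$ on $Z^s$.

The next lemma is essentially contained in the work of Colding--Minicozzi~\cite{CM} in the smooth case and of Zhu~\cite{Zhu} in the singular case.
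We include a proof of the form we need.
On a shrinker, let $L:=\Delta-\frac12x\cdot\nabla+|A|^2+\frac12$.

\begin{Lemma}\label{Lem_gap}
Let $V\neq0$ be a cyclic integral varifold shrinker with entropy below $2$ that is not a plane or a round cylinder $\IR^{k'}\times\IS^{n-k'}$, $0\leq k'\leq n-1$.
Then on some compact smooth domain in its regular part $\Sigma$, the largest Dirichlet eigenvalue of $L$ exceeds $1$.
\end{Lemma}

\begin{proof}
By~\cite[Section~2]{CMS}, $\Sigma$ is connected and $\dim\sing V\leq n-3$.
All integrals below carry the weight $e^{-|x|^2/4}$.
If the lemma fails, then
\begin{equation}\label{eq_stable}
 \int|A|^2f^2\leq\int\big(|\nabla f|^2+\tfrac12f^2\big)
\end{equation}
for Lipschitz $f$ with compact support in $\Sigma$.
All iterated tangent cones of $V$ have multiplicity one, so by Allard's theorem and~\eqref{eq_stable} their regular parts are stable.
Dimension reduction and Simons' theorem~\cite{Simons} give $\dim\sing V\leq n-7$.
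Hence there are cutoffs $0\leq\eta_j\leq1$, compactly supported in $\Sigma$, with $\eta_j\to1$ and $\int|\nabla\eta_j|^4\to0$.

Put $w:=|A|$ and $E:=|\nabla A|^2-|\nabla w|^2\geq0$.
Simons' identity $LA=A$ and~\eqref{eq_stable} with $f=w\eta$ give
\begin{equation}\label{eq_Kato}
 \int E\eta^2\leq\int w^2|\nabla\eta|^2.
\end{equation}
We now argue as in~\cite{SSY}.
The improved Kato inequality~\cite[Lemma~10.2]{CM} and $|\nabla H|\leq\frac12|x|w$ give $|\nabla w|^2\leq C(E+|x|^2w^2)$.
Combining this with~\eqref{eq_stable} and~\eqref{eq_Kato},
\[
 \int w^4\eta^2\leq C\int w^2\big(|\nabla\eta|^2+(1+|x|^2)\eta^2\big).
\]
Taking $\eta=\eta_j^2$ and using Cauchy--Schwarz shows that $\int w^4<\infty$.
Then~\eqref{eq_Kato} with $\eta=\eta_j$ gives $E\equiv0$, so $A/|A|$ is parallel where $A\neq0$.

If $A$ has rank at least two somewhere, the Codazzi equations give $\nabla A=0$ nearby.
So an open piece of $\Sigma$ lies in a round cylinder, and by analyticity and connectedness $V$ is that cylinder.
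If $A$ has rank one somewhere, its kernel is locally a fixed $(n-1)$-plane, and for the same reason $V$ splits off $\IR^{n-1}$.
Then $\sing V$ is empty and the remaining factor is an embedded shrinking curve, hence a circle.
If $A\equiv0$, then $V$ is a plane.
Each case contradicts our assumption.
\end{proof}

The following proposition is the main estimate.
It says that two flows that start $\delta^2$ apart can be within distance $\delta$ of each other only where they look convex at scale $\delta$.

\begin{Proposition}\label{Prop_separation}
Let $\delta_j\to0$, let $s_j,s_j'\in(0,s_0]$, and let $q_j\in Z^{s_j}$ with $\bt(q_j)\in[a,b]$.
Write $\rho_j$ for the parabolic distance to $Z^{s'_j}$, and suppose that for some $C<\infty$
\[
 |s_j-s'_j|\geq\delta_j^2/C,\qquad \rho_j(q_j)\leq C\delta_j.
\]
Then a subsequence of the parabolic rescalings $\delta_j^{-1}(\MM^{s_j}-q_j)$ converges to a model or to a static multiplicity-one plane.
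\end{Proposition}

\begin{proof}
Translate $q_j$ to the origin, write $\MM_j$ for $\MM^{s_j}$, and pass to a limit $\MM_\infty$ of $\delta_j^{-1}\MM_j$.

Suppose first that, along a subsequence, there are scales $r_j\to0$ with $r_j/\delta_j\to\infty$ such that $r_j^{-1}\MM_j$ converges for $t<0$ to a plane or a round shrinking cylinder centered at the origin.
In the planar case $\MM_\infty$ has entropy $1$ and is a static plane.
In the cylindrical case, the entropy bound gives $k'\leq k$, so (M3) applies.
If $H\neq0$ at some regular point of $\MM_\infty$, then up to that time $\MM_\infty$ is a limit of models.
By (M2) it has the right tangent flow at infinity, so it is a model.
Otherwise, since (M3) and convexity give $|A|\leq2|H|$, the regular part of $\MM_\infty$ is flat.
Its tangent flow at infinity then has a flat, connected regular part and is a plane, and so is $\MM_\infty$.

We now assume that no such scales exist and derive a contradiction.
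For $r\leq r_0$ put
\[
 d_j(r):=\min\big\{\rho_j(x,-r^2)\,e^{|x|^2/r^2}:(x,-r^2)\in\spt\MM_j\big\}.
\]
By~\eqref{eq_mean} with $c_2=r^{-2}$,
\begin{equation}\label{eq_local_avoid}
 \rho_j(x,t)\geq d_j(r)\,e^{-|x|^2/r^2-2n}\qquad\text{on }\spt\MM_j\cap\{-r^2\leq\bt\leq0\}.
\end{equation}
Together with~\eqref{eq_avoid} and the hypotheses, this gives
\begin{equation}\label{eq_d_bounds}
 d_j(r')\geq e^{-2n}d_j(r)\quad\text{for }r'\leq r,\qquad\quad
 \delta_j^2/C'\leq d_j(r)\leq C'\delta_j.
\end{equation}

\begin{Claim}\label{Cl_gain}
Suppose that, along a subsequence, $r_j\to0$, $r_j/\delta_j\to\infty$, and $r_j^{-1}\MM_j$ converges for $t<0$ to a self-similar flow $\sqrt{-t}\,V$.
Then there is a $\theta\in(0,\frac14)$ such that $\theta\,d_j(\theta r_j)\geq2\,d_j(r_j)$ for large $j$.
\end{Claim}

\begin{proof}
Rescale so that $r_j=1$, and put $D_j:=d_j(1)$ and $u_j:=\rho_j/D_j$.
Then $D_j\to0$ by~\eqref{eq_d_bounds}.
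By our assumption, Lemma~\ref{Lem_gap} applies to $V$.
Fix $\omega>1$ below the eigenvalue it provides, and fix $\beta\in(0,1)$ with
\[
 p:=(2\omega-1)(1-\beta)>1.
\]
Choose a compact smooth domain $\Sigma'\subset\Sigma$ with $C_n\int_{\Sigma\setminus\Sigma'}e^{-|y|^2/8}<\beta$, where $C_n$ is the constant in~\eqref{eq_kernel} below.
As $\Sigma$ is connected, $\Sigma'$ lies in the interior of a compact connected smooth domain $\Sigma''\subset\Sigma$ whose largest Dirichlet eigenvalue is $\omega''>\omega$.
Let $\varphi$ be the positive eigenfunction, scaled so that $\varphi<e^{-|x|^2-2n}$.
On $\sqrt{-t}\,\Sigma''$ the function $J:=(-t)^{1/2-\omega}\varphi(x/\sqrt{-t})$ satisfies
\begin{equation}\label{eq_Jacobi}
 (\partial_t-\Delta-|A|^2)J=-(\omega''-\omega)\,J/(-t).
\end{equation}
Below, $c$ and $C$ denote positive constants that do not depend on $\theta$ or $j$.

Fix $\theta$.
For $t\in[-1,-\theta^2]$ the convergence is smooth over $\sqrt{-t}\,\Sigma''$, so we may regard $J$ as a function on a piece of $\MM_j$.
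Let $\zeta$ be the spatial normal distance from this piece.
We assert that for large $j$ the support $Z'$ of the second flow is disjoint from $\{\zeta\leq D_jJ\}$ during this interval.
This holds at time $-1$ by~\eqref{eq_local_avoid}.
Suppose that there is a first time of contact.
At a contact point, \eqref{eq_local_avoid} gives $J\geq\zeta/D_j\geq c$, so the point lies over the interior of $\sqrt{-t}\,\Sigma''$ and $\zeta>0$.
By~\eqref{eq_spheres} every point of $Z'$ is a limit of earlier points of $Z'$.
So $D_jJ-\zeta$ has a local maximum, equal to $0$, on the part of $Z'$ up to that time.
By~\eqref{eq_MP}, the graph $\{\zeta=D_jJ\}$ moves outwards at least as fast as its mean curvature there.
But linearization shows that the difference of these two speeds is $D_j\big((\partial_t-\Delta-|A|^2)J+o(1)\big)$, which is negative by~\eqref{eq_Jacobi}.
This proves the assertion.
Since the smooth piece moves only by $O(D_j^2)$ in time $O(D_j^2)$, it follows that for large $j$ and all $\sigma\in[\theta,\frac12]$
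\begin{equation}\label{eq_regular_gain}
 u_j\geq\ell(\sigma):=c\,\sigma^{1-2\omega}\qquad\text{over }\sigma\Sigma'\text{ at time }-\sigma^2.
\end{equation}

We spread this bound over the whole flow by~\eqref{eq_mean}.
Let $q=(x,-\theta^2)\in\spt\MM_j$ with $|x|\leq\frac12$, and put $\sigma:=\max\{|x|,2\theta\}$ and $\ell:=\ell(\sigma)$.
Then
\begin{equation}\label{eq_kernel}
 \Phi_q(y,-\sigma^2)\leq C_n\sigma^{-n}e^{-|y|^2/(8\sigma^2)}.
\end{equation}
So for large $j$, uniformly in $q$, the part of the slice at time $-\sigma^2$ not lying over $\sigma\Sigma'$ has $\Phi_q$-mass at most $\beta$.
On that part, $f:=(\log\ell-\log u_j)_+$ is at most $(\log\ell)_++|y|^2+2n$ by~\eqref{eq_local_avoid}.
On the rest of the slice $f=0$ by~\eqref{eq_regular_gain}.
Hence $f(q)\leq\beta(\log\ell)_++C$, which yields $u_j(q)\geq c\,\sigma^{-p}$.
Therefore
\[
 u_j(q)\,e^{|x|^2/\theta^2}\geq c\,\theta^{-p}.
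\]
If instead $|x|>\frac12$, then the left-hand side is at least $e^{(\theta^{-2}-1)/4-2n}$ by~\eqref{eq_local_avoid}.
Since $p>1$, both bounds exceed $2/\theta$ if $\theta$ is small.
\end{proof}

By the claim, monotonicity and compactness, there is an $\eps\in(0,\frac14)$ with the following property for all large $j$.
If $r\in[\delta_j/\eps,\eps r_0]$ and
\begin{equation}\label{eq_pinched}
 \Theta(\MM_j,0,r/\eps)-\Theta(\MM_j,0,\eps r)\leq\eps,
\end{equation}
then $r'd_j(r')\geq2r\,d_j(r)$ for some $r'\in[\eps r,r/2]$.
Starting from $r=\eps r_0$, replace $r$ by $r'$ if~\eqref{eq_pinched} holds, and by $r/2$ otherwise, until $r<\delta_j/\eps$.
The number $N_j$ of steps tends to infinity.
By monotonicity, the number of steps of the second kind is bounded in terms of $\eps$, and by~\eqref{eq_d_bounds} each of them decreases $r\,d_j(r)$ by at most a fixed factor.
So at the last scale $r\,d_j(r)\geq c\,2^{N_j}\delta_j^2$ with $c>0$ independent of $j$.
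But~\eqref{eq_d_bounds} also gives $r\,d_j(r)\leq C'\delta_j^2/\eps$, a contradiction.
\end{proof}

Let $\gamma$ be the standard Gaussian measure on $\IR^{n+1}$.
We need the equality case of a well-known inequality of Brascamp--Lieb~\cite{BrL}.

\begin{Lemma}\label{Lem_convex}
Let $C$ be closed and convex, with $\gamma(C)>0$ and $\int_Cy\,d\gamma=0$.
Then $\int_C((y\cdot e)^2-1)\,d\gamma\leq0$ for every unit vector $e$, and equality implies that $C$ contains a line parallel to $e$.
\end{Lemma}

\begin{proof}
Let $w(\tau)\leq1$ be the $n$-dimensional Gaussian measure of $(C-\tau e)\cap e^\perp$.
It is log-concave by Pr\'ekopa's theorem, and positive near $0$ because $\int\tau we^{-\tau^2/2}\,d\tau=0$.
If $\kappa$ is a supergradient of $\log w$ at $0$, then $\tau(dw-\kappa w\,d\tau)$ is a nonpositive measure.
Integration by parts gives
\[
 \int(\tau^2-1)\,we^{-\tau^2/2}\,d\tau=\int e^{-\tau^2/2}\,\tau\,(dw-\kappa w\,d\tau)\leq0.
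\]
Equality forces $w=w(0)e^{\kappa\tau}$ on $\IR$, so $w$ is constant.
Then $C$ has points within a fixed distance of $\tau e$ for all $\tau$, and by convexity it contains a line parallel to $e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_density}]
By Proposition~\ref{Prop_barriers}, it suffices to construct $k$-barriers in a given $\WW$.
Choose $0<s_*\leq s_0/5$ so small that $\KK^{5s_*}\setminus\Int\KK^0\subset\WW$ on $[a,b]$.
By Lemma~\ref{Lem_nearby} we may also assume that, in a slightly enlarged tube, all $\KK^s$ with $0<s\leq5s_*$ are subgraphs of $C^1$-small functions.

For an integer $N$ and a constant $\alpha>0$, to be chosen, let
\[
 h:=(b-a)/N,\qquad \delta:=\sqrt{h/\alpha},\qquad t_i:=a+ih\quad(0\leq i\leq N).
\]
To construct $\Omega^+$, put $E^s:=\{v\leq s\}$ and $s(i):=(1+i/N)s_*$.
To construct $\Omega^-$, put $E^s:=\{v>s\}$ and $s(i):=(4-i/N)s_*$.
In both cases $E^{s(i)}\subset E^{s(i+1)}$, and the two constructions are identical from here on.
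Define
\[
 F(x,t_i):=\gamma\big(\delta^{-1}(E^{s(i)}_{t_i}-x)\big),
\]
and interpolate linearly in $t$.

\begin{Claim}\label{Cl_spectral}
There are $\alpha,\eps>0$ such that for all large $N$, at every point $(x,t)$ with $t\in[t_i,t_{i+1}]$ and $\frac14\leq F\leq\frac34$, one of the following holds:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $\delta|\nabla F|>\eps$;
\item $F(x,t_{i+1})-F(x,t_i)>\eps$;
\item $\delta^2D^2F$ has at least $n-k+1$ eigenvalues below $-\eps$.
\end{enumerate}
\end{Claim}

\begin{proof}
If not, then for each fixed $\alpha$ there is a sequence of counterexamples with $N\to\infty$ and $\eps\to0$.
Center at $(x,t_i)$ and rescale by $\delta^{-1}$, so that $t_{i+1}$ becomes $\alpha$.
Let $f_0$ and $f_1$ be subsequential weak-$*$ limits of the indicator functions of $E^{s(i)}_{t_i}$ and $E^{s(i+1)}_{t_{i+1}}$.
Write $\gamma(f):=\int f\,d\gamma$.
Some convex combination $f$ of $f_0$ and $f_1$ satisfies $\gamma(f_1)\leq\gamma(f)\leq\gamma(f_0)$ and
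\begin{equation}\label{eq_limit}
\begin{gathered}
 \tfrac14\leq\gamma(f)\leq\tfrac34,\qquad\int yf\,d\gamma=0,\\
 \int(y\otimes y-I)f\,d\gamma\ \text{ has at most $n-k$ negative eigenvalues.}
\end{gathered}
\end{equation}

Since $\gamma(f_0)\geq\frac14$, the sets $E^{s(i)}_{t_i}$ stay within bounded distance of the origin.
The larger sets $E^{s(i+1)}_{t_i}$ do not contain arbitrarily large balls around the origin, since otherwise comparison with shrinking spheres would give $f_1\equiv1$.
So $Z^{s(i)}_{t_i}$ and $Z^{s(i+1)}_{t_i}$ both have points at bounded rescaled distance from the origin.
As $|s(i+1)-s(i)|$ is a fixed multiple of $\delta^2$, Proposition~\ref{Prop_separation} applies.
Thus the rescalings of $\MM^{s(i)}$ subconverge to a model or a plane, which bounds convex sets $C_t$.

The complement of the limit flow in spacetime has two components.
Along a subsequence, the indicator function of $E^{s(i)}$ converges to a function $\chi$ that equals $0$ or $1$ on each of them.
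We have $f_0=\chi(\cdot,0)$ and $f_1\geq\chi(\cdot,\alpha)$, so $\chi$ is not constant.
If the limit is a model and $\chi$ is the indicator function of its outside, then
\[
 \gamma(C_\alpha)\geq1-\gamma(f_1)\geq\max\{\gamma(C_0),\tfrac14\}.
\]
This is impossible, because $C_t$ is strictly shrinking.
So $\chi(\cdot,t)$ is the indicator function of $C_t$, where in the planar case we choose the half-space accordingly.
From $f_1\geq\mathbf 1_{C_\alpha}$ and $\gamma(f_1)\leq\gamma(C_0)$ we obtain
\[
 \int|f-\mathbf 1_{C_0}|\,d\gamma\leq2\gamma(C_0\setminus C_\alpha).
\]
By~\eqref{eq_spheres}, the set $C_0\setminus C_\alpha$ lies within distance $\sqrt{2n\alpha}$ of $\partial C_0$.

Now let $\alpha\to0$.
The convex sets $C_0$ subconverge to a convex set $C$, and $f\to\mathbf 1_C$ in $L^1(\gamma)$.
Hence $\mathbf 1_C$ satisfies~\eqref{eq_limit}.
By (M2), $C$ is a half-space or is bounded by a slice of a model.
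A half-space is excluded by $\int_Cy\,d\gamma=0$.
So $C$ contains no affine subspace of dimension $k+1$.
By Lemma~\ref{Lem_convex}, the matrix in~\eqref{eq_limit} is negative semidefinite with kernel of dimension at most $k$.
This is a contradiction.
\end{proof}

Fix such $\alpha$ and $\eps$, and let $N$ be large.
Extend $F$ constantly in time beyond $[a,b]$ and mollify it in $t$, at a scale so much smaller than $\eps h$ that $F$, $\delta\nabla F$ and $\delta^2D^2F$ vary by much less than $\min\{\eps,1\}$ at that scale.
Add $\delta^3\psi$, where $\psi$ is a fixed smooth compactly supported function that equals $\mp z$ on the tube.
Call the result $\td F$, and let $\Omega^\pm:=\{\td F\geq c\}$ for a regular value $c\in(\frac13,\frac23)$.

By the uniform continuity of $v$, we have on $[a,b]$, for large $N$,
\[
 \KK^0\subset\Omega^+\subset\{v<\tfrac52s_*\},\qquad
 \{v\geq5s_*\}\subset\Omega^-\subset\{v>\tfrac52s_*\}.
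\]
So the two domains are disjoint and satisfy (B1).
Near each fiber of the tube, the sets being convolved are bounded by graphs in the direction of that fiber.
Hence $\pm\partial_zF$ is at most a Gaussian tail, which is exponentially small in $\delta^{-2}$.
It follows that $\pm\partial_z\td F<0$, which gives (B2).

Finally, consider a point as in (B3).
It lies outside the tube, so its time is not close to $a$ or $b$.
There $\nabla\td F=0$, $\partial_t\td F<0$ and $D^2u=D^2\td F/|\partial_t\td F|$.
If $D^2u$ had at most $n-k$ negative eigenvalues, then alternatives (1) and (3) of Claim~\ref{Cl_spectral} would fail at all times entering the mollification.
So (2) would hold at all those times, and $\partial_t\td F\geq\eps/h-C\delta^3>0$.
This contradiction proves (B3).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor_entropy}]
We may assume that $M$ is not a round sphere.
By~\cite{CM}, a small isotopy then strictly lowers its entropy: if $M$ is not a shrinker we run the flow for a short time, and otherwise we use the entropy instability of $M$.
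So we may assume that $\la(M)<\la(\IS^{n-k-1})$.
Apply Theorem~\ref{Thm_density}(i) to an outermost flow starting from $M$, with $T$ beyond the extinction time.
The function $-\bt$ decomposes $\XX$ into handles of index at most $k$.
Therefore $H_j(\XX)=0$ for $j>k$, and $H_{j+1}(\XX,\partial\XX)=0$ for $j<n-k$.
So $M':=\partial\XX$ has no homology in degrees $k<j<n-k$.

If $\WW$ is thin, $M'$ lies in a collar of $M$ and is homologous to $M$ there.
The projection $M'\to M$ thus has total degree one.
By Poincar\'e duality it is surjective on homology, which proves the first assertion.

If $k=0$, then $\XX$ is a union of disks and $M'$ is a union of spheres.
The projection lifts to the universal cover of $M$ and has total degree one, so $M$ is simply connected.
Thus $M$ is a homotopy sphere.
By van Kampen's theorem and the Mayer--Vietoris sequence, the domain it bounds is contractible.
For $n\geq5$ this domain is diffeomorphic to a ball by the $h$-cobordism theorem~\cite{Milnor}, and every smoothly embedded ball in $\IR^{n+1}$ is isotopic to a round one.
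For $n\leq4$ the isotopy statement is contained in~\cite{CMS}.
\end{proof}

\section{The two-dimensional case}\label{sec_2d}

For $n=2$, critical points of index at least $2$ correspond to compressions and to the vanishing of spheres, and neither increases the genus.
Building on the expanders of Hoffman--Mart\'in--White~\cite{HMW}, Chen~\cite{Chen} constructed compact Brakke flows in $\IR^3$ that are smooth except at a single point and whose genus increases.
They are two-sided, because the complement of a point in spacetime is simply connected.
So Theorem~\ref{Thm_main} is false for $n=2$, although $1$-barriers exist.
This also shows that the condition $2k\geq n+1$ cannot be dropped from Proposition~\ref{Prop_barriers}.

For outermost flows of surfaces, the conclusion of Theorem~\ref{Thm_main} does hold, as a consequence of known results.
By~\cite{CCMS,CCS,BK}, the initial surface is a smooth limit, from the outside, of surfaces whose flows $\MM_j$ have only multiplicity-one spherical and cylindrical singularities.
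The supports of these flows converge to $Z$.
By the compactness and multiplicity-one theorems of Bamler--Kleiner~\cite{BK}, the convergence is smooth and of multiplicity one over $\RR'$.
For large $j$, resolve $\MM_j$ on $[a,b]$ by~\cite{BSW}, very close to its singular set.
A time-preserving diffeomorphism along the fibers of the tube moves the result onto $Z$ over a neighborhood of $\RR$.
Extending by $Z$ outside $[a,b]$ gives a Morse resolution of $\MM$ with indices at least $2$.

\begin{thebibliography}{99}

\bibitem{AS} L.~Ambrosio and H.~M.~Soner, \emph{A measure theoretic approach to higher codimension mean curvature flows}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. \textbf{25} (1997).

\bibitem{BK} R.~H.~Bamler and B.~Kleiner, \emph{On the multiplicity one conjecture for mean curvature flows of surfaces}, arXiv:2312.02106.

\bibitem{BL} R.~H.~Bamler and Y.~Lai, \emph{Classification of ancient cylindrical mean curvature flows and the Mean Convex Neighborhood Conjecture}, arXiv:2512.24524.

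\bibitem{BSW} R.~H.~Bamler, F.~Schulze and L.~Wang, \emph{Morse resolution of mean curvature flows with cylindrical singularities}, arXiv:2609.18687.

\bibitem{BW1} J.~Bernstein and L.~Wang, \emph{A topological property of asymptotically conical self-shrinkers of small entropy}, Duke Math. J. \textbf{166} (2017).

\bibitem{BW2} J.~Bernstein and L.~Wang, \emph{Closed hypersurfaces of low entropy in $\IR^4$ are isotopically trivial}, Duke Math. J. \textbf{171} (2022).

\bibitem{BrL} H.~J.~Brascamp and E.~H.~Lieb, \emph{On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems}, J. Funct. Anal. \textbf{22} (1976).

\bibitem{Chen} J.~Chen, \emph{Genus increase in closed mean curvature flows}, arXiv:2610.35000.

\bibitem{CCMS} O.~Chodosh, K.~Choi, C.~Mantoulidis and F.~Schulze, \emph{Mean curvature flow with generic initial data}, Invent. Math. \textbf{237} (2024).

\bibitem{CCMSlow} O.~Chodosh, K.~Choi, C.~Mantoulidis and F.~Schulze, \emph{Mean curvature flow with generic low-entropy initial data}, Duke Math. J. \textbf{173} (2024).

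\bibitem{CCS} O.~Chodosh, K.~Choi and F.~Schulze, \emph{Mean curvature flow with generic initial data II}, arXiv:2302.08409.

\bibitem{CMS} O.~Chodosh, C.~Mantoulidis and F.~Schulze, \emph{Mean curvature flow with generic low-entropy initial data II}, arXiv:2309.03856.

\bibitem{CM} T.~H.~Colding and W.~P.~Minicozzi~II, \emph{Generic mean curvature flow I; generic singularities}, Ann. of Math. \textbf{175} (2012).

\bibitem{DHS} J.~M.~Daniels-Holgate, O.~Hershkovits and G.~Sz\'ekelyhidi, \emph{Generic mean curvature flow has finitely many singularities}, arXiv:2610.12763.

\bibitem{Ecker} K.~Ecker, \emph{Regularity theory for mean curvature flow}, Birkh\"auser, 2004.

\bibitem{HWentropy} O.~Hershkovits and B.~White, \emph{Sharp entropy bounds for self-shrinkers in mean curvature flow}, Geom. Topol. \textbf{23} (2019).

\bibitem{HWfat} O.~Hershkovits and B.~White, \emph{Nonfattening of mean curvature flow at singularities of mean convex type}, Comm. Pure Appl. Math. \textbf{73} (2020).

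\bibitem{HWavoid} O.~Hershkovits and B.~White, \emph{Avoidance for set-theoretic solutions of mean-curvature-type flows}, Comm. Anal. Geom. \textbf{31} (2023).

\bibitem{HMW} D.~Hoffman, F.~Mart\'in and B.~White, \emph{Expanders for mean curvature flow and counterexamples to Ilmanen's genus-reduction conjecture}, arXiv:2605.09657.

\bibitem{Ilmanen} T.~Ilmanen, \emph{Elliptic regularization and partial regularity for motion by mean curvature}, Mem. Amer. Math. Soc. \textbf{108} (1994).

\bibitem{Ishii} H.~Ishii, \emph{On the equivalence of two notions of weak solutions, viscosity solutions and distribution solutions}, Funkcial. Ekvac. \textbf{38} (1995).

\bibitem{Milnor} J.~Milnor, \emph{Lectures on the $h$-cobordism theorem}, Princeton University Press, 1965.

\bibitem{SSY} R.~Schoen, L.~Simon and S.-T.~Yau, \emph{Curvature estimates for minimal hypersurfaces}, Acta Math. \textbf{134} (1975).

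\bibitem{Sha} J.-P.~Sha, \emph{$p$-convex Riemannian manifolds}, Invent. Math. \textbf{83} (1986).

\bibitem{Simons} J.~Simons, \emph{Minimal varieties in Riemannian manifolds}, Ann. of Math. \textbf{88} (1968).

\bibitem{Stone} A.~Stone, \emph{A density function and the structure of singularities of the mean curvature flow}, Calc. Var. Partial Differential Equations \textbf{2} (1994).

\bibitem{SWX} A.~Sun, Z.~Wang and J.~Xue, \emph{Passing through nondegenerate singularities of mean curvature flows}, preprint, 2025.

\bibitem{Sz} G.~Sz\'ekelyhidi, \emph{Mean convex flows with surgery}, arXiv:2606.00964.

\bibitem{WhiteTopology} B.~White, \emph{The topology of hypersurfaces moving by mean curvature}, Comm. Anal. Geom. \textbf{3} (1995).

\bibitem{WhiteStrat} B.~White, \emph{Stratification of minimal surfaces, mean curvature flows, and harmonic maps}, J. Reine Angew. Math. \textbf{488} (1997).

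\bibitem{WhiteReg} B.~White, \emph{A local regularity theorem for mean curvature flow}, Ann. of Math. \textbf{161} (2005).

\bibitem{WhiteCyclic} B.~White, \emph{Currents and flat chains associated to varifolds, with an application to mean curvature flow}, Duke Math. J. \textbf{148} (2009).

\bibitem{Wu} H.~Wu, \emph{Manifolds of partially positive curvature}, Indiana Univ. Math. J. \textbf{36} (1987).

\bibitem{Zhu} J.~J.~Zhu, \emph{On the entropy of closed hypersurfaces and singular self-shrinkers}, J. Differential Geom. \textbf{114} (2020).

\end{thebibliography}

\end{document}
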